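# The sharp order of fluctuations of internal DLA on supercritical percolation clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that internal diffusion-limited aggregation with $N$ particles on the supercritical percolation cluster of $\mathbb Z^d$ deviates from a ball by exactly the order $(\log N)^{1+\frac1{2(d-1)}}$. This holds for every $d\ge2$ and every $p\in(p_c,1)$. The upper bound rests on a large-scale regularity theory up to the boundary. The lower bound comes from traps.

## 1. Introduction

Fix $d\ge2$ and $p_c(d)<p<1$. Let $\mathcal C$ be the infinite cluster of Bernoulli bond percolation on $\mathbb Z^d$, and let $\theta=\mathbb P(0\in\mathcal C)$. On the event $\{0\in\mathcal C\}$, internal DLA starts from $A_0=\emptyset$. The set $A_{N+1}$ is $A_N$ together with the first vertex outside $A_N$ visited by a new simple random walk on $\mathcal C$ started at $0$.

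Let $B_r$ be the Euclidean ball of radius $r$ about $0$, and define $R_N$ by $\theta|B_{R_N}|=N$. The fluctuation is
$$F_N=\inf\{t\ge0:\ \mathcal C\cap B_{R_N-t}\subset A_N\subset B_{R_N+t}\}.$$

**Previous results.** On the full lattice, Lawler, Bramson and Griffeath [LBG] proved $F_N=o(R_N)$. Asselah and Gaudillière [AG1] and Jerison, Levine and Sheffield [JLS] improved this to $O(\log N)$ for $d=2$ and $O(\sqrt{\log N})$ for $d\ge3$. The latter bound is sharp [AG2].

On $\mathcal C$, Shellef [Sh] proved the inner half of the shape theorem, and Duminil-Copin, Lucas, Yadin and Yehudayoff [DLYY] proved the outer half. Thus
$$F_N=o(R_N)\quad\text{almost surely.}\tag{1.1}$$
The method of [DLYY] was designed to bypass the lack of harmonic measure estimates on $\mathcal C$. To my knowledge (1.1) has not been improved; see the recent account in [BSY].

**Theorem 1.** Let $\gamma=1+\frac1{2(d-1)}$. There are constants $0<c<C<\infty$, depending only on $d$ and $p$, such that almost surely on $\{0\in\mathcal C\}$,
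$$c(\log N)^\gamma\le F_N\le C(\log N)^\gamma\qquad\text{for all sufficiently large }N.$$

In the plane the order is $(\log N)^{3/2}$. In particular, the logarithmic bounds for $\mathbb Z^d$ fail for every $p<1$. The theorem concerns the larger of the inner and outer errors, and we do not determine the two separately.

The exponent has a simple origin. Near a sphere of radius $R$ there are chambers of volume of order $(\log R)^{d/(d-1)}$, attached to $\mathcal C$ by necks of length of order $\log R$. Filling one takes about $(\log R)^{2\gamma}$ visits to the mouth of the neck. A vertex at depth $t$ in the aggregate has had only about $t^2$ visits.

**Method.** We use the idea of Bella, Fischer, Josien and Raithel [BFJR], which goes back to Avellaneda and Lin [AL]. Boundary regularity is transferred from the homogenized operator to the random one by an iteration over scales, and duality then gives decay of the Dirichlet Green function. We do this on $\mathcal C$, down to the scale $(\log R)^{1+o(1)}$ (Theorem 9). We deduce a mean value property that locates the boundary of the aggregate to within $(\log R)^\gamma$ (Proposition 11).

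The known corrector bounds on $\mathcal C$ have stretched exponential tails with an unspecified exponent. Used directly, they lose an unspecified power of $\log R$. Section 4 avoids this loss by subdividing bad cubes, in the spirit of the partitions of Armstrong and Dario [AD], and counting them.

## 2. Notation and cited results

Write $B(x,r)$ for open balls and $\mathcal C(x,r)=\mathcal C\cap B(x,r)$. The cube $Q=Q(x,s)=x+[-s,s]^d$ has *size* $s$, and $kQ=Q(x,ks)$. Sums and suprema of functions on $\mathcal C$ run over vertices of $\mathcal C$.

The symbols $\partial^k$ and $\Delta$ denote continuum derivatives. The lattice derivatives are
$$\nabla_iu(x)=u(x+e_i)-u(x),\qquad \operatorname{div}g(x)=\sum_i\big(g_i(x)-g_i(x-e_i)\big).$$
Let $a_i(x)$ be the indicator that $\{x,x+e_i\}$ is an edge of $\mathcal C$. Put $(a\nabla u)_i=a_i\nabla_iu$ and $\mathcal Lu=\operatorname{div}(a\nabla u)$. We call $u$ subharmonic where $\mathcal Lu\ge0$.

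For finite $S\subset\mathcal C$, let $G_S$ be the Green function of $-\mathcal L$ with zero values outside $S$. Let $\tau_S$ be the exit time of the walk $X$ from $S$. Let $\pi x$ be the vertex of $\mathcal C$ nearest to $x$ in the sup norm, with ties broken lexicographically, and put $\tilde u=u\circ\pi$.

If $u$ is subharmonic in $10Q$, testing with $\chi^2(u-\min_{10Q} u)$ and with $\chi$, for cutoffs $\chi$, gives the Caccioppoli inequalities
$$\mathcal E_Q(u):=\Big(s^{-d}\sum_{4Q}|a\nabla u|^2\Big)^{1/2}\le \frac Cs\operatorname*{osc}_{10Q}u,\qquad \sum_Q\mathcal Lu\le Cs^{d-2}\operatorname*{osc}_{10Q}u.\tag{2.1}$$

Write $Z=\mathcal O(b)$ if $\|Z\|_{L^m(\mathbb P)}\le Cm^Cb$ for all $m\ge1$. This is equivalent to a stretched exponential tail for $Z/b$. Such bounds can be added, integrated and multiplied. Put $\vartheta(s)=\sqrt{\log(2+s)}$ if $d=2$, and $\vartheta=1$ if $d\ge3$.

Besides (1.1), we use the following results.

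**(P1)** [PP, AP] Call $Q$ *regular* if the configuration in $10Q$ has a cluster $\mathcal C_Q$ that meets every subcube of $10Q$ of size $s/4$ and contains every open path in $10Q$ of diameter at least $s$. This has probability at least $1-Ce^{-cs}$.

**(P2)** [AP], [GaM, §2] Each of the following events has probability at most $Ce^{-cs}$:

- $\operatorname{dist}(x,\mathcal C)>s$;
- $x$ lies in a finite cluster of diameter greater than $s$;
- $x,y\in\mathcal C$ and their graph distance $d_{\mathcal C}(x,y)$ exceeds $s$, provided $s\ge C|x-y|$.

Moreover, half-spaces percolate [GrM].

**(P3)** [Da, Theorem 1] There are correctors $\phi_j$ on $\mathcal C$ with $\mathcal L(x_j+\phi_j)=0$ and $(\phi_j(x)-\phi_j(y))1_{\{x,y\in\mathcal C\}}=\mathcal O(\vartheta(|x-y|))$.

**(P4)** [Gu, Proposition 1.1] Let $\bar a>0$ be the effective conductivity. Extend $q_j=a(e_j+\nabla\phi_j)-\bar ae_j$ to be constant on unit cells. If $r\ge1$ and $0\le k(y)\le r^{-d}e^{-|y|/r}$, then $(k*q_j)(x)=\mathcal O(r^{-d/2})$.

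**Scales.** Fix $0<\varepsilon\le1/(100d)$. Constants may depend on $d,p,\varepsilon$. Let $R$ run through the powers of $2$, and put
$$\ell=\log R,\qquad h_0=\ell^{1+20\varepsilon},\qquad h=\ell^\gamma .$$
Then $\ell\ll h_0\ll h$ and $h^2=\ell\cdot\ell^{d/(d-1)}$.

An event depending on $R$ is *likely* if its failure probabilities are summable in $R$. By Borel–Cantelli, once an event is shown to be likely we assume that it holds and that $R$ is large. Lemmas 2, 3 and 5 concern balls of radius of order $R^2$. Everything after them takes place within distance $CR$ of the origin.

## 3. Geometry and exit estimates

For $A\subset\mathcal C$, let $\partial A$ be its edge boundary in $\mathcal C$. Part (b) below is a variant of the isoperimetric inequalities of [BM, MR, Pe].

**Lemma 2.** For a suitable $C_0$, the following is likely.

(a) Every point of $B_{R^2}$ is within $C_0\ell$ of $\mathcal C$. Every finite cluster meeting $B_{R^2}$ has diameter less than $C_0\ell$. For $x,y\in\mathcal C\cap B_{R^2}$, we have $d_{\mathcal C}(x,y)\le C_0(|x-y|+\ell)$.

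(b) Call $A$ *large* if $|A|\ge C_0\ell^{d/(d-1)}$ or $\operatorname{diam}A\ge C_0\ell$. Every large connected $A\subset\mathcal C\cap B_{R^2}$ satisfies $|\partial A|\ge c|A|^{(d-1)/d}$.

*Proof.* Part (a) follows from (P2) by a union bound.

For (b), fix a large constant $s$ and put $Q_z=Q(2sz,s)$. Regularity of $Q_z$ is finitely dependent and has probability close to $1$. At most $C^n$ connected sets of $n$ sites contain a given site. Hence it is likely that every connected set of at least $\ell$ sites $z\in B_{R^2}$ has $Q_z$ regular for at least half of its sites.

Let $\Gamma$ be the exterior $*$-boundary of $\{z:Q_z\cap A\ne\emptyset\}$. It is connected [Ke, Lemma 2.23]. By this and the Loomis–Whitney inequality,
$$|\Gamma|\ge c\max\{\operatorname{diam}A,\ |A|^{(d-1)/d}\},$$
which is at least $\ell$ if $C_0$ is large.

Suppose $z\in\Gamma$ and $Q_z$ is regular. Then $A$ contains an open path from $3Q_z$ to the boundary of $10Q_z$, so $\mathcal C_{Q_z}$ meets $A$. This cluster also meets $Q_z$, which is disjoint from $A$. So $10Q_z$ contains an edge of $\partial A$, and $|\partial A|\ge c|\Gamma|$. ∎

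**Lemma 3.** Let $x\in S\subset\mathcal C\cap B_{R^2/2}$. For every ball $B$ of radius $r\ge1$,
$$G_S(x,x)\le C\ell,\qquad \sum_{y\in B}G_S(x,y)\le Ch^2+Cr^2\log\big(2+|S|r^{-d}\big),\tag{3.1}$$
$$E_x|X_{\tau_S}-x|\le C\big(\ell+|S|^{1/d}\big).\tag{3.2}$$

*Proof.* Put $g=G_S(x,\cdot)$ and $S_t=\{g>t\}$. For $0\le t<g(x)$, the set $S_t$ is connected and contains $x$, and $\sum_{e\in\partial S_t}|\nabla g(e)|=1$. In particular $|\nabla g|\le1$ on edges of $\mathcal C$.

Let $t_1$ be the least $t\ge0$ for which $S_t$ is not large. By Lemma 2(a), some vertex outside $S_{t_1}$ is within graph distance $C\ell$ of $x$. Thus $g(x)-t_1\le C\ell$, and
$$\int_{t_1}^\infty|S_t|\,dt\le Ch^2.$$

For dyadic $v\le|S|$, let $I_v=\{t<t_1:v\le|S_t|<2v\}$ and $g_v(y)=|I_v\cap[0,g(y))|$. Summing over edges of $\mathcal C$,
$$\sum|\nabla g_v|^2\le\sum|\nabla g_v||\nabla g|=|I_v|.$$
At most $4dv$ edges contribute. Lemma 2(b) and Cauchy–Schwarz give
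$$cv^{(d-1)/d}|I_v|\le\int_{I_v}|\partial S_t|\,dt=\sum|\nabla g_v|\le C(v|I_v|)^{1/2}.$$
Hence $|I_v|\le Cv^{2/d-1}$ and $\int_{I_v}|\partial S_t|\,dt\le Cv^{1/d}$. It follows that $t_1\le C\ell$ and
$$\sum_Bg\le Ch^2+C\sum_v\min(v,r^d)\,v^{2/d-1}.$$
This proves (3.1).

The function $f(y)=(|y-x|-C_0\ell-1)_+$ has zero gradient on $\partial S_t$ for $t\ge t_1$. Therefore
$$E_xf(X_{\tau_S})=-\sum\nabla f\cdot a\nabla g\le\int_0^{t_1}|\partial S_t|\,dt\le C|S|^{1/d}.\qquad∎$$

## 4. Harmonic functions on $\mathcal C$ are nearly harmonic in the weak sense

For a finitely supported vector field $g$ and a function $u$ on $\mathcal C$, define
$$\Lambda(g,u)=\sum g\cdot a\nabla u+\frac{\bar a}\theta\sum_{\mathcal C}u\operatorname{div}g .$$
For gradient fields this reads
$$\Lambda(\nabla\psi,u)=-\sum_{\mathcal C}\psi\,\mathcal Lu+\frac{\bar a}\theta\sum_{\mathcal C}u\operatorname{div}\nabla\psi.\tag{4.1}$$
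We have $\Lambda(g,u)=\Lambda_1(g,u)+\frac{\bar a}\theta\Lambda_2(\operatorname{div}g,u)$, where
$$\Lambda_1(g,u)=\sum_{\mathbb Z^d} g\cdot(a\nabla u-\bar a\nabla\tilde u),\qquad \Lambda_2(f,u)=\sum_{\mathbb Z^d}(1_{\mathcal C}-\theta)f\tilde u .$$
The form $\Lambda_1$ tests the homogenization commutator (cf. [DGO]). It is unchanged when a constant is added to $u$.

### 4.1 One cube

For a cube $Q$ of size $s$, put
$$\mathcal N_Q(f,u)=s^d\Big(\|f\|_\infty\mathcal E_Q(u)+\max_{|y-y'|\le1}|\tilde u(y')||\nabla f(y)|\Big).$$
Consider the following inequalities, required for all $u$ and all $f,g$ supported in $Q$:
$$|\Lambda_1(g,u)|\le Y\Big(\mathcal N_Q(\nabla g,u)+s^\varepsilon\sum|g||\mathcal Lu|\Big),\qquad|\Lambda_2(f,u)|\le Y\mathcal N_Q(f,u).\tag{4.2}$$

If $Q$ is regular, let $Y(Q)$ be the least $Y$ for which they hold when $\mathcal C$ is replaced by $\mathcal C_Q$ in the definitions of $a,\mathcal L,\pi$ and $1_{\mathcal C}$. Otherwise put $Y(Q)=\infty$. Thus $Y(Q)$ depends only on the edges in $10Q$.

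If $Q$ is regular and $2Q$ meets $\mathcal C$, then $\mathcal C$ and $\mathcal C_Q$ agree in $9Q$. In that case $Y(Q)$ is the best constant in (4.2) for $\mathcal C$ itself.

**Lemma 4.** For some $\sigma>0$ and all $\lambda\ge1$,
$$\mathbb P\big(Y(Q)>\lambda\vartheta(s)\big)\le Ce^{-c\lambda^\sigma}+Ce^{-cs}.$$

*Proof.* By (P1) and (P2), it suffices to prove (4.2) for $\mathcal C$ with $Y=\mathcal O(\vartheta(s))$, outside an event of probability $Ce^{-cs}$. Let $x_0$ be the centre of $Q$.

*Step 1: a negative norm.* Let $\xi$ be $1_{\mathcal C}-\theta$ or a component $q_{ji}$ of $q_j$. We claim that there is $Z=\mathcal O(\vartheta(s))$ such that
$$\Big|\sum\xi v\Big|\le Zs^{d/3}\|\nabla v\|_{3/2}\qquad\text{for all $v$ supported in }2Q.\tag{4.3}$$

First, (P4) also holds for $1_{\mathcal C}-\theta$. Indeed, $1-1_{\mathcal C}(x)$ is the sum over $n$ of the indicators that the cluster of $x$ has sup-norm radius $n$ about $x$. The $n$-th field has range of dependence $C(n+1)$ and $L^m$ norm at most $Ce^{-cn/m}$. Splitting it into independent classes and using the Marcinkiewicz–Zygmund inequality gives $\sum k\xi=\mathcal O(\|k\|_2)$. In both cases we also have $\xi(x)=\mathcal O(1)$.

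Let $\Xi$ be the piecewise constant extension of $\xi1_{3Q}$, and $V$ the multilinear interpolation of $v$. Then $|\sum\xi v-\int\Xi V|\le C\|\Xi\|_3\|\nabla v\|_{3/2}$. With $P_t=e^{t\Delta}$,
$$\int\Xi V=\int (P_{2s^2}\Xi)\,V-2\int_0^{s^2}\!\!\int P_t\Xi\;\Delta P_tV\,dt .$$
The Poincaré inequality and the Littlewood–Paley inequality [St], the latter applied to $\partial V$, give
$$s^{-1}\|V\|_{3/2}+\Big\|\Big(\int_0^\infty|\Delta P_tV|^2dt\Big)^{1/2}\Big\|_{3/2}\le C\|\nabla v\|_{3/2}.$$
So (4.3) holds with
$$Zs^{d/3}=C\|\Xi\|_3+Cs\|P_{2s^2}\Xi\|_3+C\Big\|\Big(\int_0^{s^2}|P_t\Xi|^2dt\Big)^{1/2}\Big\|_3 .$$
For $t\le2s^2$ we have $P_t\Xi(x)=\mathcal O\big((1+t)^{-d/4}e^{-|x-x_0|/s}\big)$. This follows from (P4) if $t\ge1$, and from the triangle inequality otherwise. Minkowski's inequality now gives $Z=\mathcal O(\vartheta(s))$.

*Step 2: the extension $\tilde u$.* Let $n(x)$ be the least $n\ge1$ such that $\pi x$ and all $\pi(x+e_i)$ are connected inside $Q(x,n)$. It has an exponential tail by (P2). We discard the event that $n(x)>s$ for some $x\in3Q$.

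We have $|\nabla\tilde u(x)|\le C\sum_{Q(x,n(x))}|a\nabla u|$. Hence
$$\sum_{3Q}|\nabla\tilde u|^{3/2}\le C\sum_{4Q}W|a\nabla u|^{3/2},\qquad W(y)=\sum_xn(x)^d\,1_{\{y\in Q(x,n(x))\}}=\mathcal O(1).$$
By Hölder's inequality, for all $u$,
$$\|\nabla\tilde u\|_{L^{3/2}(3Q)}\le Z's^{2d/3}\mathcal E_Q(u),\qquad Z'=\mathcal O(1).\tag{4.4}$$

*Step 3: conclusion.* The bound on $\Lambda_2$ follows from (4.3) and (4.4) with $v=f\tilde u$.

Normalize $\phi_j(\pi x_0)=0$. By (P2) and (P3), $\phi_j1_{\mathcal C}=\mathcal O(\vartheta(s))$ at each point of $2Q$, and hence $\max_{2Q}|\phi_j|=\mathcal O(s^\varepsilon)$. With repeated indices summed,
$$g\cdot(a\nabla u-\bar a\nabla\tilde u)=g_j\,q_j\cdot\nabla\tilde u-g_j\nabla\phi_j\cdot a\nabla u.$$
Summation by parts and $\operatorname{div}q_j=0$ give
$$\Lambda_1(g,u)=\sum\Big[g_j\phi_j\,\mathcal Lu+\phi_j(\cdot+e_i)\,\nabla_ig_j\;a_i\nabla_iu-q_{ji}\,\tilde u(\cdot+e_i)\nabla_ig_j\Big].$$
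Bound the first term using $\max_{2Q}|\phi_j|$, the second by Cauchy–Schwarz, and the third by (4.3) and (4.4). ∎

### 4.2 Counting and subdividing bad cubes

A *grid cube* is a cube $Q(y,s)\subset B_{R^2}$ with $s\ge2$ a power of $2$ and $y\in\frac s2\mathbb Z^d$.

**Lemma 5.** For a suitable constant $\nu$, the following is likely.

(a) Every grid cube of size at least $\ell^2$ has $Y\le\ell^\nu$.

(b) Let $\ell\le r\le10R$ and $s\ge L_r:=(\log r)^\nu$. Every ball of radius $2r$ contains at most $C\ell$ grid cubes of size $s$ with $Y>L_r$.

(c) For $z\in\mathbb Z^d\cap B_{4R}$ and $2^j\ge100d$, let $\mathcal Q_j(z)$ consist of the grid cubes $Q(y,s)$ with $\ell^2\le s\le R$ and $2^j\le|y-z|/s<2^{j+1}$. At most $C\ell$ of them have $Y>2^{j/2}h/\ell$.

*Proof.* Part (a) follows from Lemma 4 by a union bound.

In (b) there are at most $Cr^d$ cubes. For large $\nu$, the expected number of exceptional ones is at most $C$. In (c) there are at most $C\ell2^{jd}$ cubes, and we may assume $2^j\le R^2$. Since $\vartheta(s)\le Ch/\ell$, the expected number of exceptional ones is at most $C\ell$.

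In either family, each $10Q$ meets $10Q'$ for boundedly many $Q'$. In (c) this is because such cubes have comparable distances to $z$, and hence comparable sizes. So each family splits into boundedly many independent classes.

A sum of independent indicators with mean $\mu$ is at least $k$ with probability at most $(e\mu/k)^k$. For $k$ a large multiple of $\ell$, this is at most $R^{-100d}$. A union bound over lattice centres, integer radii, $s$ and $j$ completes the proof. ∎

Let $\beta$ be the cubic B-spline supported on $[-2,2]$. It is nonnegative and $C^2$, its integer translates sum to $1$, and
$$\beta(t)=\tfrac18\sum_{k=-2}^2\tbinom4{k+2}\beta(2t-k).$$
Attach to a grid cube $Q(y,s)$ the function $\prod_i\beta(2(x_i-y_i)/s)$, which vanishes outside the interior of the cube. It is a nonnegative combination of the functions attached to $5^d$ subcubes of size $s/2$, which we call children.

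Suppose we are given a ball $B(x,r)$, a collection of *bad* grid cubes, and a power of two $s_*\le r/(200d)$. Start with the sum of the functions attached to the grid cubes that meet $B(x,r+1)$ and have size in $(r/(200d),r/(100d)]$. Expand each term attached to a bad cube of size greater than $s_*$ into its children, collect equal terms, and repeat.

The coefficients stay in $[0,1]$, because expanding the entire partition of unity gives coefficients equal to $1$. We obtain functions $\beta_Q$, vanishing outside the interior of $Q$, with
$$\sum_Q\beta_Q=1\text{ on }B(x,r+1),\qquad|\nabla^k\beta_Q|\le Cs^{-k}\quad(k\le2),\qquad10Q\subset B(x,2r).\tag{4.5}$$
Every cube that occurs is good or has size $s_*$. It is either one of at most $C$ initial cubes or a child of a bad cube in $B(x,2r)$.

### 4.3 The weak estimates

Let $\ell^{1+\varepsilon}\le r\le10R$. Call $(g,u)$ *admissible on $B(x,r)$* if $g$ is supported in $B(x,r)$, the function $u$ is subharmonic with $|u|\le1$ in $B(x,2r)$, and
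$$|g|\le r^{2-d},\qquad|\nabla g|\le r^{1-d},\qquad|\tilde u(y')||\nabla^2g(y)|\le r^{-d}\quad\text{for }|y-y'|\le2 .$$
Call it *strongly admissible* if, in addition, $g\,\mathcal Lu=0$ and $\operatorname{osc}_{10Q}u\le s/r$ whenever $10Q\subset B(x,2r)$ and $Q$ has size $s\ge\ell^2$.

A *Whitney family around $z$* is a family of balls $B(x_i,r_i)$ with $|x_i-z|=100r_i$ and $h/100\le r_i\le R$, having at most $C$ members with radius in any dyadic interval.

**Proposition 6.**

(a) If $(g,u)$ is admissible on $B(x,r)$, then $|\Lambda(g,u)|\le\ell r^{2\varepsilon}$. If also $g\,\mathcal Lu=0$, then $|\Lambda(g,u)|\le\ell(\log r)^C$.

(b) Let $z\in\mathbb Z^d\cap B_{4R}$. If $(g_i,u_i)$ are strongly admissible on the balls of a Whitney family around $z$, then $\sum_i|\Lambda(g_i,u_i)|\le Ch$.

*Proof.* (a) Use (4.5) with $s_*\in[L_r,2L_r)$, declaring $Q$ bad if $Y(Q)>L_r$. By Lemma 5(b), the sum $\Lambda(g,u)=\sum_Q\Lambda(\beta_Qg,u)$ has at most $C\ell\log r$ terms.

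A cube of size $s_*$ contributes at most $Cs_*^d$. A cube with $2Q\cap\mathcal C=\emptyset$ contributes $0$. For every other cube, (4.2) holds with $Y\le L_r$. By (2.1) and admissibility,
$$\mathcal N_Q(\nabla(\beta_Qg),u)+\mathcal N_Q(\operatorname{div}(\beta_Qg),u)+\sum|\beta_Qg||\mathcal Lu|\le C(s/r)^{d-2}\le C.$$
Such a cube contributes at most $CL_rr^\varepsilon$, and at most $CL_r$ if $g\,\mathcal Lu=0$.

(b) By (a), the balls with $r_i\le\ell^{2\nu+2}$ contribute at most $\ell(\log\ell)^C\le h$ in total.

For each larger ball, use (4.5) with $s_*\in[\ell^2,2\ell^2)$, declaring $Q\in\mathcal Q_j(z)$ bad if $Y(Q)>2^{j/2}h/\ell$. Cubes of size $s_*$ have $2^{j/2}\ge\ell^\nu$, so they are good by Lemma 5(a). Thus all cubes that occur are good. They all meet $\mathcal C$, by Lemma 2(a).

Drop the index $i$. Let $c_Q$ be a value of $\tilde u$ on $2Q$ of least modulus. Then $|\tilde u-c_Q|\le\min\{s/r,2|\tilde u|\}$ on $2Q$. Also $\mathcal E_Q(u)\le C/r$ by (2.1). Write
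$$\Lambda(g,u)=\sum_Q\Big[\Lambda_1(\beta_Qg,\,u-c_Q)+\frac{\bar a}\theta\Lambda_2(\beta_Q\operatorname{div}g,\,u)\Big].$$
Both $\mathcal N_Q(\nabla(\beta_Qg),u-c_Q)$ and $\mathcal N_Q(\beta_Q\operatorname{div}g,u)$ are at most $C(s/r)^{d-1}$. For $Q\in\mathcal Q_j(z)$ this is at most $C2^{-j}$, so $Q$ contributes at most $C2^{-j/2}h/\ell$.

Now count cubes over all the balls together. There are at most $C\ell$ initial cubes. Any other cube in $\mathcal Q_j(z)$ is a child of a bad cube in some $\mathcal Q_{j'}(z)$ with $|j-j'|\le2$. Each cube lies in boundedly many of the balls $B(x_i,2r_i)$. By Lemma 5(c), each $j$ therefore accounts for at most $C\ell$ terms. Summing over $j$ gives $Ch$. ∎

## 5. Regularity up to the boundary

Fix a smooth radial probability density $\kappa$, supported in $B_{3/4}$ and positive on $\overline B_{1/2}$. Put $\kappa_r=r^{-d}\kappa(\cdot/r)$ and
$$M_ru(x)=\theta^{-1}\sum_{y\in\mathcal C}\kappa_r(x-y)u(y),\qquad x\in\mathbb R^d.$$

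Let $\ell^{1+\varepsilon}\le r\le 2R$, and let $u$ be subharmonic with $|u|\le1$ in $B(x,2r)$. For smooth $\psi\ge0$ supported in $B(x,3r/4)$, identity (4.1) and Proposition 6(a) give
$$\sum_{\mathcal C}u\,\Delta\psi\ge-C\ell r^{d+2\varepsilon}\|\partial^3\psi\|_\infty.$$
Apply this to translates of two functions. The first is $\kappa_r$. The second is the compactly supported radial solution of $\Delta\psi=\kappa_r-\kappa_{r/2}$, which is nonnegative because it is radially nonincreasing. We get
$$\Delta M_ru(x)\ge-C\ell r^{2\varepsilon-3},\qquad M_{r/2}u(x)\le M_ru(x)+C\ell r^{2\varepsilon-1}.\tag{5.1}$$

For $r\in[R,2R]$, the bound on $\Lambda_2$ in (4.2) and Lemma 5(a) give $|M_r1-1|\le C\ell^\nu/R$. Iterating (5.1) with $u=\pm1$ yields
$$|M_r1-1|\le C\ell r^{2\varepsilon-1}\qquad(\ell^{1+\varepsilon}\le r\le R).\tag{5.2}$$
In particular, $|\mathcal C(x,r)|\ge cr^d$ for $\ell^{1+5\varepsilon}\le r\le R$.

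**Lemma 7.** Let $\alpha=\varepsilon/(3d)$, $x\in\mathcal C$ and $\ell^{1+10\varepsilon}\le r\le R$. If $u$ is subharmonic with $|u|\le1$ in $B(x,3r)$, then
$$u(x)\le M_ru(x)+r^{-\alpha}.\tag{5.3}$$
Consequently, if $h_0\le r\le R$ and $u\ge0$ is subharmonic in $B(x,r)$, then
$$u(x)\le Cr^{-d}\sum_{\mathcal C(x,r)}u.\tag{5.4}$$

*Proof.* Note that $\ell\le r^{1-9\varepsilon}$. Choose $r'\in[r^{1-\varepsilon},2r^{1-\varepsilon})$ with $r/r'$ a power of $2$. By (5.1) and (5.2), on $B(x,r)$,
$$M_{r'}u\le M_ru+Cr^{-6\varepsilon},\qquad|M_{r'}1-1|\le Cr^{-6\varepsilon}.$$

Let $s\in[L_r,2L_r)$ be a power of $2$. Extend $u$ to $\mathbb Z^d$ by setting $\hat u(y)=\tilde u(y)$ if $\pi y\in Q(y,s)$, and $\hat u(y)=0$ otherwise. Consider a regular grid cube $Q$ of size $s$. If $2Q$ misses $\mathcal C$, then $\hat u=0$ on $Q$. Otherwise $\pi$ maps $Q$ into the connected set $\mathcal C_Q$, so $\operatorname{osc}_Q\hat u\le C\sum_{10Q}|a\nabla u|$.

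By Lemma 5(b), at most $C\ell$ grid cubes of size $s$ in $B(x,2r)$ are irregular. With the Caccioppoli inequality at scale $r$, this gives $\sum_{B(x,3r/2)}|\nabla\hat u|\le Cs^dr^{d-1}$. Summing differences along lattice paths,
$$\sum_{\mathcal C(x,r)}|u-M_{r'}u|\le Cr^{d-6\varepsilon}+Cr'\sum_{B(x,3r/2)}|\nabla\hat u|\le Cs^dr^{d-\varepsilon}.$$
Hence $S=\{y\in\mathcal C(x,r):u(y)>M_ru(y)+r^{-\varepsilon/3}\}$ has at most $r^{d-\varepsilon/2}$ points.

If $x\notin S$, then (5.3) holds. Suppose $x\in S$. On $B(x,r)$, the function $M_ru$ is bounded by $C$ and is $C/r$-Lipschitz. Therefore
$$u(X_{\tau_S})\le M_ru(x)+r^{-\varepsilon/3}+C|X_{\tau_S}-x|/r,$$
and this remains true when $X_{\tau_S}\notin B(x,r)$. Taking expectations and using (3.2) proves (5.3).

For (5.4), apply (5.3) $k=\lceil d/\alpha\rceil$ times in succession, with radius $r/(4k)$. The final remainder is at most $Cr^{-d}\max_{B(x,r)}u\le Cr^{-d}\sum_{B(x,r)}u$. ∎

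From now on,
$$\rho\in[R/2,3R],\qquad D=\mathcal C\cap B_\rho,\qquad\delta(y)=(\rho-|y|)_+ .$$
A *solution in a ball $B$* is a function $u$ on $\mathcal C$ with $\mathcal Lu=0$ on $D\cap B$ and $u=0$ on $(\mathcal C\setminus D)\cap B$. Then $|u|$ is subharmonic in $B$.

A *Euclidean solution in $B$* is a continuous function that is harmonic in $B\cap B_\rho$ and zero on $B\setminus B_\rho$. Since $B_\rho$ is convex, Euclidean solutions in $B(x,r)$ satisfy the classical estimate
$$\operatorname{Lip}\big(v;B(x,r/2)\big)\le Cr^{-1}\sup|v|.\tag{5.5}$$

**Lemma 8.** There is $\alpha_2\in(0,\varepsilon]$ with the following property. Let $h_0/2\le r\le R$, and let $u$ be a solution in $B(x,r)$ with $|u|\le1$ there. Then there is a Euclidean solution $v$ in $B(x,r/2)$ with $|v|\le C$, such that $|u-v|\le Cr^{-\alpha_2}$ on $\mathcal C(x,r/2)$.

*Proof.* Put $r'=r^{1-\varepsilon}\ge\ell^{1+10\varepsilon}$. Suppose $x_0\in\partial B_\rho$, $s\ge r'$ and $B(x_0,4s)\subset B(x,r)$. Then $u$ vanishes on at least $cs^d$ vertices of $\mathcal C(x_0,s/4)$. By (5.2), and (5.3) applied to $|u|$,
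$$\sup_{B(x_0,s/4)}|u|\le(1-c)\sup_{B(x_0,4s)}|u|.$$
Iterating gives $|u|\le C((\delta+r')/r)^{\alpha_1}$ in $B(x,3r/4)$, for some $\alpha_1\in(0,1)$. The function $w=M_{r'}u$ satisfies the same bound in $B(x,r/2)$.

At points of $B(x,r/2)$ with $\delta\ge4r'$, apply (5.1) and (5.3) to $\pm u$. This gives
$$|\Delta w|\le Cr^{-2-4\varepsilon},\qquad|u-w|\le (r')^{-\alpha}\ \text{ on }\mathcal C.$$

Let $v$ be harmonic in $B(x,r/2)\cap B_\rho$ with boundary values $\min(1,\delta/r')\,w$, and extend it by zero. The function $\delta^{\alpha_1}$ is concave on $B_\rho$, so it is a barrier and $|v|\le C(\delta/r)^{\alpha_1}$.

Thus $u,v,w$ are all $O(r^{-\varepsilon\alpha_1})$ where $\delta\le4r'$. Where $\delta>4r'$, the maximum principle gives $|v-w|\le C(r^{-\varepsilon\alpha_1}+r^{-4\varepsilon})$. ∎

**Theorem 9 (Lipschitz estimate up to the boundary).** Let $x\in B_{20R}$ and $h_0\le s\le r\le R$. Every solution $u$ in $B(x,r)$ satisfies
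$$\operatorname*{osc}_{\mathcal C(x,s)}u\le C\,\frac sr\operatorname*{osc}_{\mathcal C(x,r)}u .$$

*Proof.* For $s_k=100^{-k}r\ge h_0$, put $b_k=s_k^{-1}\operatorname{osc}_{\mathcal C(x,s_k)}u$.

If $B(x,s_k/2)\subset B_\rho$, apply Lemma 8 in that ball to $u$ minus one of its values, and add the constant back. Otherwise $u$ vanishes somewhere in $\mathcal C(x,s_k)$, and we apply Lemma 8 to $u$. In both cases we get a Euclidean solution $v_k$ in $B(x,s_k/4)$ with
$$|u-v_k|\le Cs_k^{1-\alpha_2}b_k\ \text{ on }\mathcal C(x,s_k/4),\qquad\operatorname{Lip}\big(v_k;B(x,s_k/8)\big)\le Cb_k.$$

The cluster is $C_0\ell$-dense and $\ell\le s_k^{1-\alpha_2}$. Hence $|v_{k+1}-v_k|\le Cs_k^{1-\alpha_2}b_k$ throughout $B(x,s_{k+1}/16)$.

Put $\lambda_k=\operatorname{Lip}(v_k;B(x,s_{k+1}))$. Applying (5.5) to $v_{k+1}-v_k$, and comparing $u$ with $v_k$, we obtain
$$\lambda_0\le Cb_0,\qquad\lambda_{k+1}\le\lambda_k+Cs_k^{-\alpha_2}b_k,\qquad b_{k+1}\le2\lambda_k+Cs_k^{-\alpha_2}b_k .$$
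Therefore $\max_kb_k\le Cb_0+Ch_0^{-\alpha_2}\max_kb_k$. For large $R$ the last term is absorbed. ∎

## 6. The Green function and a mean value property

**Lemma 10.** Let $z\in D$, $\max\{h_0,\delta(z)\}\le t\le R$ and $H=G_D(\cdot,z)$. For $r\ge h/2$,
$$\sum_{B(z,2r)}H\le Cr^2\log(2+t/r),\tag{6.1}$$
$$H(y)\le Ctr^{1-d}\min\Big\{1,\frac{t+\delta(y)}r\Big\}\qquad\text{if }|y-z|=r.\tag{6.2}$$

*Proof.* We first allow $r\ge h/4$. The function $w=\sum_{y\in B(z,2r)}G_D(\cdot,y)$ attains its maximum in $B(z,2r)$. We claim that
$$\max w\le Cr^2\log(2+t/r),$$
which implies (6.1). Put $s=\max(r,t)$ and let $K$ be a large constant. If $Ks\ge R$, the claim follows from (3.1) with $S=D$.

Otherwise put $S=D\cap B(z,Ks)$. The function $x\mapsto P_x(X_{\tau_S}\in D)$ is a solution in $B(z,Ks)$ that vanishes somewhere in $B(z,2s)$. By Theorem 9 it is at most $1/2$ on $B(z,2s)$, if $K$ is large. The Markov property and (3.1) give
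$$\max w\le Cr^2\log(2+t/r)+\tfrac12\max w,$$
proving the claim.

Now let $y\in D$ with $|y-z|=r$. The function $w'=\sum_{y'\in B(y,r/10)}G_D(\cdot,y')$ is at most $w$ and is a solution in $B(z,r/10)$. If $r\ge20t$, Theorem 9 gives $w'(z)\le\operatorname{osc}_{B(z,2t)}w'\le Ctr$. If $r<20t$, the same bound follows from the claim. By (5.4),
$$H(y)\le Cr^{-d}w'(z)\le Ctr^{1-d}.$$

Finally, suppose $r\ge h/2$ and $t+\delta(y)\le r/20$. The function $H$ vanishes somewhere in $B(y,2t+2\delta(y))$. Theorem 9 in $B(y,r/10)$ then gives the additional factor in (6.2). ∎

Assume from now on that $0\in\mathcal C$.

**Proposition 11.** For each $\eta\in(0,1/20]$ there is $K$ such that the following holds for large $R$. Let $Kh\le t\le R/100$. Let $z\in D$ satisfy $\eta t\le\delta(z)\le t$, and put $H=G_D(\cdot,z)$. Let $f$ be smooth and radial, with
$$1_{B_{\rho-t}}\le f\le1_{B_{\rho-\eta t}},\qquad|\partial f|\le2/(\eta t).$$
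Let $U$ be the radial solution of $\Delta U=f$ on $\mathbb R^d\setminus\{0\}$ that vanishes near infinity. Then
$$\Big|\,\theta H(0)\int f-\sum_{\mathcal C}fH-\frac\theta{\bar a}U(z)\Big|\le\eta t^2 .$$

*Proof.* In this proof constants may depend on $\eta$, but not on $K$. We take $K\ge10/\eta$.

*Step 1: from the ball to a smooth average near $0$.* Let $\psi$ be the compactly supported radial solution of $\Delta\psi=f-(\int f)\kappa_{R/8}$. It equals $U$ outside $B_{R/8}$. The radial equation gives
$$|\partial\psi|\le C\delta,\qquad|\partial^2\psi|\le C,\qquad|\partial^3\psi|\le C/(t+\delta).$$

Let $\chi$ be a standard cutoff, equal to $1$ on $B(z,2h)$ and supported in $B(z,4h)$. Put $\psi_1=\psi-\chi\,(\psi-\psi(z))$ and $g=\nabla\psi_1$. Then $g$ vanishes in $B(z,2h-1)$ and outside $B_\rho$, so $g\,\mathcal LH=0$. By (4.1),
$$\Lambda(g,H)=U(z)+\frac{\bar a}\theta\sum_{\mathcal C}H\operatorname{div}\nabla\psi_1.\tag{6.3}$$

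Let $r=|y-z|\ge h$ and $|y'-y|\le2$. Using $\delta(y)\le r+t$, the bound $|\pi y'-y|\le C\ell$, and (6.2), we find
$$|g(y)|\le C(r+t),\quad|\nabla g(y)|\le C\Big(1+\frac tr\Big),\quad\tilde H(y')\sup_{B(y,3)}|\partial^3\psi_1|\le\frac{Ct}{r^d}\Big(1+\frac tr\Big).\tag{6.4}$$

Take a smooth partition of unity $(\zeta_i)$ on the support of $g$, subordinate to a Whitney family around $z$. By (6.2), (6.4) and Theorem 9, the pairs
$$\Big(\frac{\zeta_ig}{C(r_i+t)r_i^{d-2}},\ \frac H{Ctr_i^{1-d}}\Big)$$
are strongly admissible. The product of the two denominators is $Ct(1+t/r_i)$. Use Proposition 6(b) for the balls with $r_i\ge t$ and Proposition 6(a) for the others. This gives
$$|\Lambda(g,H)|\le Cht+Ct^2\ell(\log h)^C/h=Cht+o(t^2).$$

Using (6.1) inside $B(z,5h)$ and (6.4) outside it,
$$\sum H\,|\operatorname{div}\nabla\psi_1-\Delta\psi|\le Cht\log(t/h)+Ct\ell+Ct^2/h .$$
Inserting both estimates in (6.3) yields
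$$\Big|\,\theta M_{R/8}H(0)\int f-\sum_{\mathcal C}fH-\frac\theta{\bar a}U(z)\Big|\le Cht\log(t/h)+o(t^2).\tag{6.5}$$

*Step 2: from the smooth average to $H(0)$.* In $B_{R/3}$, the function $H$ is harmonic and at most $CtR^{1-d}$. By Theorem 9, $u=H-H(0)$ has oscillation at most $CstR^{-d}$ on every ball of radius $s\ge h_0$ in $B_{R/4}$.

Let $\psi_2$ be the compactly supported radial solution of $\Delta\psi_2=\kappa_{R/8}-\kappa_h$. Then $|\partial^k\psi_2(y)|\le C(h+|y|)^{2-d-k}$ for $k=1,2,3$.

Split $\nabla\psi_2$ into a piece supported in $B_{2h}$ and pieces subordinate to a Whitney family around $0$. On a ball of radius $r$, the pair formed by the piece and $u$ becomes strongly admissible after dividing the piece by $C/r$ and $u$ by $CrtR^{-d}$. Proposition 6 gives $|\Lambda(\nabla\psi_2,u)|\le ChtR^{-d}$.

Replacing $\operatorname{div}\nabla\psi_2$ by $\Delta\psi_2$ in (4.1) costs at most $C\ell tR^{-d}$. Since $|M_hu(0)|\le ChtR^{-d}$, we conclude that $|M_{R/8}u(0)|\le ChtR^{-d}$.

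Step 1 of the proof of Lemma 4 shows that $M_{R/8}1(0)-1=\mathcal O(1/R)$. Since $h^{-2}$ is summable over dyadic $R$, it is likely that $|M_{R/8}1(0)-1|\le h/R$. Therefore
$$|M_{R/8}H(0)-H(0)|\le ChtR^{-d}.$$

Combining this with (6.5), the total error is at most $Cht\log(t/h)+o(t^2)$. This is at most $\eta t^2$ when $K$ and $R$ are large. ∎

## 7. Proof of the upper bound

Fix the environment. Let $\mathbf P$ and $\mathbf E$ refer to the aggregation process. If $\Phi\ge0$ on $\mathcal C$ and $\mathcal L\Phi\le0$ on $S$, then
$$\mathbf E\Big[1_{\{A_N\subset S\}}\prod_{y\in A_N}\Phi(y)\Big]\le\Phi(0)^N.\tag{7.1}$$
Indeed, given $A_n\subset S$, optional stopping bounds the mean of $\Phi$ at the next added vertex by $\Phi(0)$. This is a multiplicative form of the martingales of [JLS], and is close to the Laplace transform argument of [AG1].

### 7.1 The inner bound

Fix a small $\eta$ and put $t=Kh$, with $K$ from Proposition 11. For $z\in\mathcal C$ with $R\le|z|<2R$, put
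$$\rho=|z|+t/2,\qquad N=\lceil\theta|B_\rho|\rceil,\qquad H=G_D(\cdot,z).$$
Choose $f$ as in Proposition 11 with $f=1$ on $B_{\rho-2\eta t}$. In the radial variable $U''\ge f$, so $U(z)\ge t^2/20$.

The layer $\{0<\delta\le2\eta t\}$ is at distance at least $2t/5$ from $z$. It has at most $C\eta tr^{d-1}$ lattice points within distance $r$ of $z$. On it, (6.2) gives $H(y)\le Ct^2|y-z|^{-d}$. Thus $\sum(1-f)H\le C\eta t^2$, with $C$ independent of $\eta$. For small $\eta$, Proposition 11 yields
$$NH(0)-\sum H\ge ct^2.$$
By (3.1) and Lemma 10, we also have $\max H\le C\ell$ and $\sum H^2\le C\ell t^2$.

Apply (7.1) with $S=\mathcal C\setminus\{z\}$ and $\Phi=1-\lambda H$, where $\lambda$ is a small multiple of $1/\ell$. Since $\log(1-x)\ge-x-x^2$ on $[0,1/2]$,
$$\mathbf P(z\notin A_N)\le\exp\Big(-\lambda\Big(NH(0)-\sum H\Big)+\lambda^2\sum H^2\Big)\le\exp\big(-c\ell^{d/(d-1)}\big).$$

This is summable over $z$. Also, every fixed vertex is eventually occupied: until then, each particle has a fixed positive chance of settling on a fixed path to it. Hence there is a constant $K_1$ such that, almost surely, for all large $N$ and with $R\le R_N<2R$,
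$$\mathcal C\cap B_{R_N-K_1h}\subset A_N.\tag{7.2}$$

### 7.2 No thin tentacles

The next lemma is an analogue of the thin tentacle lemma of [JLS]. Its proof uses shells, as there and in [DLYY].

**Lemma 12.** There is $b>0$ such that, for $R\le|x|\le3R$, $h\le m\le R$ and every $N$,
$$\mathbf P\big(x\in A_N,\ |A_N\cap B(x,m/2)|\le bm^d\big)\le R^{-10d}.$$

*Proof.* Let $k_0$ be the least power of $2$ above $bm^d$. For large constants $C_1,C_2$, put
$$k_j=2^{-j}k_0,\qquad w_j=C_1(\ell+k_j^{1/d}),\qquad r_0=m/2,\qquad r_{j+1}=r_j-2w_j.$$
Let $J$ be the first index with $k_J\le C_2\ell$. Since $\sum_{j<J}w_j\le C(\ell\log m+b^{1/d}m)$, we have $r_J\ge m/4$ if $b$ is small. Put $V_j=|A_N\cap B(x,r_j)|$.

Fix $j<J$. Call a particle a *trial* if it enters $B(x,r_j-w_j)$ no later than it settles, and the aggregate at its release has at most $k_j$ vertices in $B(x,r_j)$. Apply (3.2), from the entrance point, to the occupied part of $B(x,r_j)$. If $C_1$ is large, each trial has conditional probability at least $15/16$ of settling in $B(x,r_j)\setminus B(x,r_{j+1})$. Call this a success.

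If $V_j\le k_j$ and $V_{j+1}>k_j/2$, there are more than $k_j/2$ failures and fewer than $k_j/2$ successes. So at least $k_j/2$ failures occur among the first $k_j$ trials. This has probability at most $2^{k_j}16^{-k_j/2}=2^{-k_j}$.

For large $C_2$, these probabilities sum to at most $R^{-10d}$. Outside these events, $V_0\le k_0$ implies $V_J\le C_2\ell$. But $A_N$ is connected and contains $0$, so $x\in A_N$ implies $V_J\ge r_J-1>C_2\ell$. ∎

### 7.3 The outer bound

Let $R\le R_N<2R$. Choose $\eta$ small in terms of $b$, and then $K_2$ large. Let $x\in\mathcal C$ be such that $m=|x|-R_N$ lies in $[K_2h,R/400]$. Put
$$\rho=R_N+2m,\qquad t=4m,\qquad T=\mathcal C(x,m/2).$$

Choose $f$ as in Proposition 11 with $1_{B_{R_N-2\eta t}}\le f\le1_{B_{R_N-\eta t}}$. We may assume $\eta t\ge K_1h$. Every $z\in T$ has $t/8\le\delta(z)\le t$ and $U(z)=0$. Moreover, $N-\theta\int f\le C\eta tR^{d-1}$. Proposition 11 and (6.2) give
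$$NG_D(0,z)-\sum_yf(y)G_D(y,z)\le C\eta m^2\qquad(z\in T),\tag{7.3}$$
with $C$ independent of $\eta$.

Let $u(y)$ be the probability that the walk from $y$ hits $T$ before leaving $D$. Then $u=\sum_{z\in T}e(z)G_D(\cdot,z)$ with $e\ge0$. The total mass $\sum e$ is the Dirichlet energy of $u$. Comparison with a cutoff supported in $B(x,m)$ gives $\sum e\le Cm^{d-2}$.

By (6.2), $u(y)\le C\min\{1,(m/|y-x|)^{d-1}\}$. Together with (7.3), this yields
$$Nu(0)-\sum fu\le C\eta m^d\le\tfrac12bm^d,\qquad\sum u^2\le C\ell m^d .$$

Let $E$ be the event that (7.2) holds, $A_N\subset D$, and $|A_N\cap T|>bm^d$. On $E$,
$$\sum_{A_N}u\ge\sum fu+bm^d\ge Nu(0)+\tfrac12bm^d.$$
Apply (7.1) with $S=D$ and $\Phi=1+\lambda u$, where $\lambda$ is a small multiple of $1/\ell$. We get
$$\mathbf P(E)\le\exp\big(-\tfrac12\lambda bm^d+C\lambda^2\ell m^d\big)\le\exp\big(-c\ell^{d/(d-1)}\big).$$

By this bound and Lemma 12, the probability that (7.2) holds and $x$ is a farthest point of $A_N$ from $0$ is at most $2R^{-10d}$. This is summable over $x$ and $N$. Farthest points with $m>R/400$ are excluded by (1.1).

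So almost surely $A_N\subset B_{R_N+K_2h}$ for all large $N$. With (7.2), this proves the upper bound in Theorem 1. ∎

## 8. Proof of the lower bound

Fix a small $\eta>0$, and put $n=\lfloor\eta\ell\rfloor$ and $k=\lfloor(\eta\ell)^{1/(d-1)}\rfloor$. For $x\in\mathbb Z^d$, the *neck* is the straight path from $x$ to $z=x-ne_1$. The *chamber* is the lattice cube $T=Q(z-ke_1,k)$. Say there is a *trap at $x$* if the following hold.

1. The neck is open, and all other edges at its interior vertices are closed. All other edges leaving $T$ are closed. All edges joining two boundary vertices of $T$ are open.
2. At least $V=\lceil\theta|T|/2\rceil$ vertices of $T$ are joined to the boundary of $T$ by open paths.
3. The vertex $x$ is joined to distance $C_0\ell$ by an open path in $\{y:y_1\ge x_1\}$.

These three events depend on disjoint sets of edges. The first prescribes at most $C\eta\ell$ edges, so it has probability at least $e^{-C\eta\ell}$. This is where $p<1$ is used. The second has probability at least $\theta/2$, since the expected number of such vertices is at least $\theta|T|$. The third has probability at least $c$, by half-space percolation. For small $\eta$, a trap therefore has probability at least $R^{-1/4}$.

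For each integer $j\in[R/2,2R]$, choose $\lceil R^{1/2}\rceil$ lattice points within distance $\sqrt d$ of $\partial B_j$ and at mutual distances at least $\ell^2$. Their trap events are independent. So it is likely that, for every $j$, one of these points carries a trap. By Lemma 2(a), its neck and at least $V\ge c\ell^{d/(d-1)}$ vertices of its chamber belong to $\mathcal C$.

Let $R\le R_N<2R$. By the upper bound, there is a constant $K$ such that, almost surely for large $N$,
$$A_{N'}\subset B_{R_N-h},\qquad\text{where }N'=N-\lceil KhR^{d-1}\rceil.\tag{8.1}$$
Let $\zeta\in(0,1/2)$ be a small constant. Since $\ell\ll h$, we can choose a trap whose neck and chamber lie in $B_{R_N-\zeta h}\setminus B_{R_N-2\zeta h}$. Put $\rho=R_N+\zeta h$.

Suppose that (8.1) holds and $F_N<\zeta h$. Then the chamber is empty at time $N'$ and has at least $V$ occupied vertices at time $N$. Also, none of the first $N$ particles leaves $D$ before settling. Hence at least $V$ of the independent walks numbered $N'+1,\dots,N$ hit $z$ before leaving $D$.

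The value $G_D(z,z)$ is the effective resistance from $z$ to $\mathcal C\setminus D$, so it is at least $n$. By (6.2) with $t=3\zeta h\ge h_0$, each walk hits $z$ before leaving $D$ with probability
$$\frac{G_D(0,z)}{G_D(z,z)}\le\frac{C\zeta hR^{1-d}}n,$$
where $C$ does not depend on $\zeta$.

The number of such walks is therefore binomial with mean at most $CK\zeta h^2/n$. Since $h^2/n\le C\ell^{d/(d-1)}$, this mean is at most $V/10$ when $\zeta$ is small. It follows that
$$\mathbf P\big(F_N<\zeta h\text{ and (8.1) holds}\big)\le(e/10)^V\le\exp\big(-c(\log N)^{d/(d-1)}\big).$$
This is summable in $N$. So almost surely $F_N\ge\zeta h\ge c(\log N)^\gamma$ for all large $N$, which completes the proof of Theorem 1. ∎
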